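\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\hmu}{\mathrm{h}_{\mu}}
\newcommand{\Hmu}{\mathrm{H}_{\mu}}
\newcommand{\htop}{\mathrm{h}_{\mathrm{top}}}
\newcommand{\dmu}{\,\mathrm{d}\mu}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{corollaryletter}[theoremletter]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Mutants of Cantor minimal systems\\ and the exact cocycle tails that change entropy}
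\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Correia proved that certain odometers are strongly orbit equivalent to systems of any positive entropy, with cocycles that miss $\log$-integrability by an iterated logarithm. We give the optimal form of this theorem.

Let $\tau$ be non-increasing with $\sum\tau(n)/n=+\infty$. Every Cantor minimal homeomorphism is strongly orbit equivalent to one of any prescribed entropy in $[0,+\infty]$, with cocycles whose tails are at most $\tau$ for all invariant measures. The whole entropy function can be prescribed. In the measure-theoretic setting, the same tails suffice to connect any odometer to any Bernoulli shift.

Conversely, entropy is preserved as soon as the series converges for the pointwise minimum of the tails of the two cocycles. In particular, one $\log$-integrable cocycle is enough.
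\end{abstract}

{\small\noindent\textbf{MSC-classification:} Primary 37A35; Secondary 37A20, 37B05.}

\tableofcontents

\section{Introduction}

Let $S$ and $T$ be aperiodic probability measure-preserving (p.m.p.) bijections of a standard probability space $(X,\mu)$, with the same orbits. Their \textit{cocycles} are the maps $c_S,c_T\colon X\to\Z$ given by
$$Sx=T^{c_S(x)}x\quad\text{and}\quad Tx=S^{c_T(x)}x.$$
Two systems are \textit{orbit equivalent} if they can be conjugated into this position. By Dye's theorem~\cite{Dye}, this is always possible for ergodic systems. Quantitative orbit equivalence~\cite{DKLT} asks how small the cocycles can be made, usually by requiring them to be \textit{$\varphi$-integrable}: $\int\varphi(|c|)\dmu<+\infty$. In this paper we determine how small they can be when the entropy changes.

We also treat the topological version of the problem. Two Cantor minimal homeomorphisms are \textit{strongly orbit equivalent}~\cite{GPS} if, after a topological conjugation, they have the same orbits everywhere and each cocycle is discontinuous at no more than one point.

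\paragraph{The theorems of Kerr--Li and Correia.}
Kerr and Li~\cite{KL} showed that $S$ and $T$ have the same entropy if both cocycles have finite Shannon entropy. This applies when both are $\log$-integrable~\cite{CJLT}. In the other direction, Correia introduced odomutants and used them to quantify a theorem of Boyle and Handelman~\cite{BH}.

\begin{theorem*}[{\cite[Theorem~C]{Cor}}]
Let $S$ be an odometer whose supernatural number is divisible by $p^\infty$ for some prime $p$, and let $0<\alpha\leq+\infty$. Then $S$ is strongly orbit equivalent to a Cantor minimal homeomorphism of topological entropy $\alpha$, with cocycles that are $\varphi_m$-integrable for all $m$, where $\varphi_m(t)=\log t/\log^{(\circ m)}t$.
\end{theorem*}

Optimal bounds have since been found for odometers~\cite{NP} and for rank-one systems~\cite{CP}, but these results stay within zero entropy. Without bounds on the cocycles, much more is known. Every strong orbit equivalence class contains systems of zero entropy~\cite{BH}. Sugisaki~\cite{Su1,Su2} proved that it contains all entropies, and subshifts of all finite entropies; see~\cite{CD} for a recent refinement. Downarowicz and Serafin~\cite{DS} characterized the functions $\mu\mapsto\hmu(T)$ that occur on a given Choquet simplex.

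\paragraph{An optimal quantitative Boyle--Handelman theorem.}
We work with tail bounds, which are finer than integrability conditions.

\begin{definition}
Let $\tau\colon\N^*\to\R_+$ be non-increasing. A map $c\colon X\to\Z\setminus\{0\}$ is \textbf{$\tau$-bounded} if
$$\mu(|c-1|\geq n)\leq\tau(n)\quad\text{for every }n\geq1.$$
We say that $\tau$ is \textbf{thick} if $\sum_{n\geq 1}\tau(n)/n=+\infty$.
\end{definition}

A $\tau$-bounded map satisfies $\mu(|c|>n)\leq\tau(n)$, so it is $\log$-integrable when $\tau$ is not thick. No regularity is required of a thick function. It may decay like $1/(\log n\log\log n)$, or it may drop arbitrarily fast between long plateaus. Let $\M(S)$ denote the simplex of $S$-invariant probability measures.

\begin{theoremletter}\label{thA}
Let $S$ be any minimal homeomorphism of the Cantor set $X$, and let $\tau$ be thick. Let $g\colon\M(S)\to[0,+\infty]$ be the sum of a series of affine upper semicontinuous maps $\M(S)\to\R_+$. Then there is a minimal homeomorphism $T$ of $X$ such that
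\begin{enumerate}
\item the identity is a strong orbit equivalence between $S$ and $T$, so that $\M(T)=\M(S)$;
\item both cocycles are $\tau$-bounded for every $\mu\in\M(S)$;
\item $\hmu(T)=g(\mu)$ for every $\mu\in\M(S)$.
\end{enumerate}
If $g$ is finite and upper semicontinuous, $T$ can be chosen topologically conjugate to a subshift. In particular, $\htop(T)$ can be any $\alpha\in[0,+\infty]$, and $T$ can be a subshift when $\alpha<+\infty$.
\end{theoremletter}

The conditions on $g$ are necessary (Section~\ref{secfunctions}), and so is the condition on $\tau$ (Theorem~\ref{thC}). Given countably many non-decreasing maps $\varphi=o(\log)$, a suitable $\tau$ makes the cocycles $\varphi$-integrable for all of them (Lemma~\ref{gauge}). Thus Theorem~\ref{thA} contains Correia's theorem.

As in~\cite{BH,Cor}, we obtain $T$ by permuting the subcolumns of nested towers, keeping the first and the last in place. The permutations come from a sorting principle: $a^\ell$ words of length $\ell$ on $a$ letters carry almost no information once their order is forgotten. This principle goes back to the theory of decreasing sequences of partitions, see Vershik~\cite{Ver} and Heicklen~\cite{Hei}. To reach every thick $\tau$, we use many values of $\ell$ at the same step, in disjoint parts of a tower. A pigeonhole argument then lets us both lower and raise the entropy.

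\paragraph{From odometers to Bernoulli shifts.}
In the measure-theoretic setting we can also identify the system $T$. For aperiodic ergodic systems, we write $S\approx T$ if, for every thick $\tau$, they are orbit equivalent with $\tau$-bounded cocycles. Bernoulli shifts are assumed non-trivial and may have infinite entropy.

\begin{theoremletter}\label{thB}
The relation $\approx$ is an equivalence relation. Moreover:
\begin{enumerate}
\item every class contains systems of every entropy in $[0,+\infty]$;
\item $S\approx S\times R$ for every aperiodic ergodic $S$ and every Bernoulli shift $R$;
\item all odometers and all Bernoulli shifts belong to the same class.
\end{enumerate}
\end{theoremletter}

So in~\cite[Theorem~B]{Cor}, the measure-theoretic form of Correia's theorem, the odometer can be arbitrary and $T$ can be the Bernoulli shift of entropy $\alpha$.

\paragraph{The converse.}
The next result only uses, at each scale, the better of the two cocycles.

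\begin{theoremletter}\label{thC}
Let $S$ and $T$ be aperiodic p.m.p.\ bijections with the same orbits. If
$$\sum_{n\geq1}\frac1n\min\big(\mu(|c_S|>n),\ \mu(|c_T|>n)\big)<+\infty,$$
then $\hmu(S)=\hmu(T)$.
\end{theoremletter}

There is therefore no gap between flexibility and rigidity, even when the two cocycles are subject to different conditions.

\begin{corollaryletter}\label{corD}
\begin{enumerate}
\item Let $\tau',\tau''\colon\N^*\to\R_+$ be non-increasing. An odometer $S$ and a Bernoulli shift $T$ admit an orbit equivalence with $c_S$ $\tau'$-bounded and $c_T$ $\tau''$-bounded if and only if $\min(\tau',\tau'')$ is thick.
\item Let $\varphi,\psi\colon\R_+\to\R_+$ be non-decreasing. Entropy is preserved by all orbit equivalences with $c_S$ $\varphi$-integrable and $c_T$ $\psi$-integrable if and only if $\log t=O(\varphi(t)+\psi(t))$ as $t\to+\infty$.
\end{enumerate}
\end{corollaryletter}

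\paragraph{Outline of the paper.}
Section~\ref{secprel} gathers background, and Section~\ref{secmut} defines mutants and estimates their cocycles. Sections~\ref{secA}, \ref{secB} and~\ref{secC} contain the proofs of Theorems~\ref{thA}, \ref{thB} and~\ref{thC}. Two combinatorial lemmas are proved in Appendix~\ref{app}.

\section{Preliminaries}\label{secprel}

\subsection{Entropy}

We refer to~\cite{Dow} for standard facts. Logarithms are in base $2$, and $\eta(p)=-p\log p-(1-p)\log(1-p)$. A countably valued measurable map $\xi$ is identified with the partition it induces. We will often use Gibbs' inequality: if $q$ is a measure of mass at most $1$ on the values of $\xi$, then
\begin{equation}\label{gibbs}
\Hmu(\xi)\leq\int-\log q(\xi(x))\dmu(x).
\end{equation}
Given a p.m.p.\ bijection $T$, let $I_m^T(x)$ be minus the logarithm of the probability of the value $\xi(x)$, conditioned on the values $\xi(T^{-1}x),\ldots,\xi(T^{-m}x)$. The map $I_0=I_0^T$ does not depend on $T$. If $\Hmu(\xi)=\int I_0\dmu$ is finite, then $\int I_m^T\dmu\to\hmu(T,\xi)$.

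The following standard lemma computes entropy from the names of columns.

\begin{lemma}\label{names}
Let $\xi$ take values in a finite set $A$. Let $B_n$ be sets that meet almost every $T$-orbit, have bounded return times $r_n$, and satisfy $\mu(B_n)\to0$. For $x\in B_n$ put $w_n(x)=(\xi(T^ix))_{0\leq i<r_n(x)}$, and let $q_n$ be the law of $w_n$ under $\mu(\,\cdot\mid B_n)$. Then
$$\Phi_n:=\int_{B_n}-\log q_n(w_n)\dmu\longrightarrow\hmu(T,\xi).$$
\end{lemma}

\begin{proof}
Write $p=\mu(B_n)$. The map equal to $w_n$ on $B_n$ and constant elsewhere has entropy $\eta(p)+\Phi_n$, and its $T$-translates determine $\xi$. So $\hmu(T,\xi)\leq\eta(p)+\Phi_n$.

Conversely, Kac's formula gives
\begin{equation}\label{kac}
\int_{B_n}-\log\big(p(1-p)^{r_n-1}\big)\dmu=\eta(p).
\end{equation}
Fix $m$ and draw a random word as follows. Its length is $r$ with probability $p(1-p)^{r-1}$. Its first $m$ letters are uniform, and each later letter follows the conditional law of $\xi$ given the $m$ previous ones. By~\eqref{gibbs} and~\eqref{kac},
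$$\Phi_n\leq\eta(p)+mp\log|A|+\int I^T_m\dmu.$$
Let $n$, and then $m$, tend to infinity.
\end{proof}

\subsection{Kakutani--Rokhlin partitions}

Let $S$ be a minimal homeomorphism of the Cantor set $X$. Fix $x^-\in X$ and put $x^+=S^{-1}x^-$. A \textbf{Kakutani--Rokhlin sequence}~\cite{HPS} is a refining sequence of clopen partitions
$$\p_n=\{S^iB_v\mid v\in V_n,\ 0\leq i<h_v\},\qquad \p_0=\{X\},$$
whose mesh tends to $0$, such that the bases $B_n=\bigsqcup_{v\in V_n}B_v$ decrease to $\{x^-\}$ and the return time to $B_n$ equals $h_v$ on $B_v$. The elements of $V_n$ are called \textbf{towers}, and we put $\bar h_n=\max_{v\in V_n}h_v$.

Such sequences are built inductively. By taking for $B_{n+1}$ a small clopen neighbourhood of $x^-$ and splitting it, we can make $\p_{n+1}$ refine any given clopen partition and have arbitrarily large minimal height. We always arrange that the mesh and the diameter of the base tend to $0$.

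An \textbf{$n$-column} of the tower $v\in V_n$ is a finite set $\{x,Sx,\ldots,S^{h_v-1}x\}$ with $x\in B_v$. Its \textbf{bottom} is $x$ and its \textbf{top} is $S^{h_v-1}x$. An $(n+1)$-column of a tower $u$ is a union of consecutive $n$-columns $C_1,\ldots,C_L$. The integer $L=L(u)\geq h_u/\bar h_n$ and the towers $v_1,\ldots,v_L$ of these columns only depend on $u$.

If a function $f$ is constant on the atoms of $\p_n$, we denote by $f(v)$ its sum over a column of $v\in V_n$. Then $\sum_{v\in V_n}\mu(B_v)f(v)=\int f\dmu$ for all $\mu\in\M(S)$.

\subsection{Entropy functions}\label{secfunctions}

Let $T$ be a homeomorphism of the Cantor set, and let $(\mathcal Q_j)_{j\geq0}$ be refining clopen partitions whose mesh tends to $0$, with $\mathcal Q_0$ trivial. Then $\hmu(T)$ is the sum of the non-negative affine maps $\hmu(T,\mathcal Q_j)-\hmu(T,\mathcal Q_{j-1})$. Each of them is upper semicontinuous, being the infimum over $n$ of the continuous maps $\frac1n\Hmu\big(\bigvee_{i<n}T^{-i}\mathcal Q_j\mid\bigvee_{i<n}T^{-i}\mathcal Q_{j-1}\big)$. For a subshift, one term suffices. So the conditions on $g$ in Theorem~\ref{thA} are necessary.

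\begin{lemma}\label{approx}
Let $g\colon\M(S)\to\R_+$ be affine and upper semicontinuous. There are locally constant maps $f_n\colon X\to\R$, $n\geq0$, such that for every $\mu\in\M(S)$,
$$\int f_n\dmu>0,\qquad\int(f_n-f_{n+1})\dmu>2^{-n-3},\qquad\int f_n\dmu\to g(\mu).$$
\end{lemma}

\begin{proof}
On a metrizable compact convex set, an affine upper semicontinuous map is a non-increasing limit of continuous affine maps $a_n$. Moreover, every continuous affine map is a uniform limit of restrictions of continuous affine maps of the ambient space; see~\cite[\S I.1]{Alf} for both facts. So we can choose a locally constant $f_n$ with $|\int f_n\dmu-a_n(\mu)-2^{-n}|<2^{-n-2}$ on $\M(S)$.
\end{proof}

We will combine this with a classical consequence of compactness. If $f$ is continuous and $\int f\dmu>\delta$ for all $\mu\in\M(S)$, then the average of $f$ over every long enough orbit segment exceeds $\delta$.

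\subsection{Tails and integrability}

If $\tau$ is thick, then so is $n\mapsto\delta\tau(Cn)$ for all $\delta>0$ and $C\in\N^*$.

\begin{lemma}\label{gauge}
Let $\varphi_1,\varphi_2,\ldots\colon\R_+\to\R_+$ be non-decreasing, with $\liminf_{t\to\infty}(\varphi_1+\cdots+\varphi_k)(t)/\log t=0$ for every $k$. There is a thick $\tau$ such that every $\tau$-bounded map is $\varphi_m$-integrable for all $m$.
\end{lemma}

\begin{proof}
Choose increasing integers $t_k$ with $1+(\varphi_1+\cdots+\varphi_k)(t_k)\leq2^{-k}\log t_k$, and put $\tau(n)=\sum_{k:\,t_k>n}1/\log t_k$. Each $k$ contributes at least $\ln2$ to $\sum\tau(n)/n$, so $\tau$ is thick. If $c$ is $\tau$-bounded, then
$$\int\varphi_m(|c|)\dmu\leq\varphi_m(1)+\sum_{n\geq1}\big(\varphi_m(n+1)-\varphi_m(n)\big)\tau(n)\leq\varphi_m(1)+\sum_k\frac{\varphi_m(t_k)}{\log t_k}<+\infty.$$
\end{proof}

\section{Mutants}\label{secmut}

\subsection{Definition}

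The following construction extends the odomutants of~\cite{Cor} to arbitrary Cantor minimal homeomorphisms. Let $S$ be such a homeomorphism, with a Kakutani--Rokhlin sequence. For every $n\geq0$ and every $(n+1)$-column $C=C_1\sqcup\cdots\sqcup C_L$, let $\sigma_C$ be a permutation of $\{1,\ldots,L\}$ that fixes $1$ and $L$ and is a Borel function of the bottom of $C$.

We define a \textbf{new order} on every column by induction. The $0$-columns are singletons. The column $C$ is listed as $C_{\sigma_C(1)},\ldots,C_{\sigma_C(L)}$, each $C_i$ being listed in its own new order. The bottom of a column remains its first point, and the top remains its last point.

\begin{definition}
The \textbf{mutant} associated to $(\sigma_C)$ is the following map $T$. If $x\neq x^+$, then $Tx$ is the successor of $x$ in the new order of any column of which $x$ is not the top. We set $Tx^+=x^-$.
\end{definition}

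The same definition applies to the product of $S$ with a Borel bijection $R$. The columns are then the orbit segments of $S\times R$ lying above the columns of $S$, and we set $T=S\times R$ above $x^+$.

\subsection{Orbit equivalence between a system and its mutants}

A permutation $\sigma$ of $\{1,\ldots,L\}$ is \textbf{$\tau$-cheap} if it fixes $1$ and $L$, and if both $\pi=\sigma$ and $\pi=\sigma^{-1}$ satisfy
$$\big|\{1\leq i<L\ :\ |\pi(i+1)-\pi(i)-1|\geq t\}\big|\leq\tau(t)L\quad\text{for every }t\geq1.$$
Given a thick $\tau$, we define thick functions by
$$\tau_n(t)=2^{-n-1}\tau(\bar h_nt).$$

\begin{proposition}\label{mutant}
\begin{enumerate}
\item A mutant $T$ is a bijection with the same orbits and the same invariant measures as $S$.
\item If $\sigma_C$ is $\tau_n$-cheap for every $n\geq0$ and every $(n+1)$-column $C$, then both cocycles are $\tau$-bounded for every invariant probability measure.
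\item If, for each $n$, the permutation of an $n$-column is a locally constant function of its bottom, then $T$ is a minimal homeomorphism and both cocycles are continuous on $X\setminus\{x^+\}$.
\end{enumerate}
The first two items also hold for the mutants of $S\times R$.
\end{proposition}

\begin{proof}
The map $T$ is a bijection from $X\setminus S^{-1}B_n$ onto $X\setminus B_n$ for every $n$, so it is a bijection of $X$. If $x\neq x^+$, the points $x$, $Sx$ and $Tx$ lie in a common column, which is an orbit segment for both maps. So the orbits are the same. Each map is piecewise a power of the other, hence the invariant measures are the same.

The sets $D_n=S^{-1}(B_n\setminus B_{n+1})$, $n\geq0$, partition $X\setminus\{x^+\}$. Let $x\in D_n$, let $C$ be its $(n+1)$-column, and write $\sigma=\sigma_C$. Then $x$ is the top of $C_{\sigma(i)}$ for some $i<L$, and $Tx$ is the bottom of $C_{\sigma(i+1)}$. Up to sign, $c_T(x)-1$ is the total size of $|\sigma(i+1)-\sigma(i)-1|$ consecutive $n$-columns. Hence
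$$|c_T(x)-1|\leq\bar h_n\,|\sigma(i+1)-\sigma(i)-1|.$$
So $C$ contains at most $\tau_n(\lceil t/\bar h_n\rceil)L\leq2^{-n-1}\tau(t)|C|$ points of $D_n\cap\{|c_T-1|\geq t\}$. This set therefore has measure at most $2^{-n-1}\tau(t)$, and we sum over $n$. The same argument with $\sigma^{-1}$ bounds $c_S$. None of this changes for $S\times R$.

Under the hypothesis of the third item, both cocycles are locally constant on each open set $X\setminus S^{-1}B_n$. Since $T(S^{-1}B_n)=B_n$, the map $T$ is also continuous at $x^+$. It is thus a homeomorphism, and its orbits are dense.
\end{proof}

\subsection{Two combinatorial tools}

The next lemma is the key use of thickness. Permutations act on sequences by $\lambda\circ\sigma=(\lambda_{\sigma(1)},\ldots,\lambda_{\sigma(L)})$.

\begin{lemma}[Sorting]\label{sorting}
Let $\Lambda$ be a finite set, $\tau$ a thick function and $\eps>0$. For every large enough $L$, there is a group $G_L$ of $\tau$-cheap permutations of $\{1,\ldots,L\}$ which has at most $2^{\eps L}$ orbits on $\Lambda^L$.
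\end{lemma}

A non-empty set $W$ of $d$-tuples is a \textbf{tree} with \textbf{branching numbers} $N_1,\ldots,N_d$ if, for every $j$, each prefix of length $j-1$ of an element of $W$ extends to exactly $N_j$ such prefixes of length $j$. The prefixes of length $1$ are its \textbf{roots}. A tree contains trees with any smaller positive branching numbers, whose roots can be chosen freely among its own.

\begin{lemma}[Pigeonhole]\label{pigeon}
If a tree with branching numbers $N_1,\ldots,N_d$ is split into at most $D$ classes, then one class contains a tree with branching numbers $\lceil N_1/D\rceil,\ldots,\lceil N_d/D\rceil$.
\end{lemma}

Both lemmas are proved in Appendix~\ref{app}.

\section{On the entropy functions in a strong orbit equivalence class}\label{secA}

This section is devoted to Theorem~\ref{thA}. Write $g=\sum_{j\in J}g_j$, where each $g_j\colon\M(S)\to\R_+$ is affine and upper semicontinuous. We take $J=\{1\}$ if $g$ is finite and upper semicontinuous, and $J=\N^*$ otherwise. Let $(f_{j,n})_{n\geq0}$ be given by Lemma~\ref{approx} for $g_j$, and put
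$$J_n=\{j\in J\mid j\leq n\},\qquad\eps_n=2^{-n-5}.$$
We build a Kakutani--Rokhlin sequence, a mutant $T$, and maps $\rho_j\colon X\to A_j$ to finite sets, in such a way that $\rho_j$ adds $g_j(\mu)$ to the entropy. At step $n$ we only list candidates for the permutations of the $n$-columns. The choice among them is made at step $n+1$.

\subsection{The induction hypothesis}

After step $n\geq1$, we have the following objects:
\begin{itemize}
\item partitions $\p_0,\ldots,\p_n$ and maps $\rho_j$, such that $\rho_j$ and $f_{j,n}$ are constant on the atoms of $\p_n$ for $j\in J_n$;
\item for $1\leq m<n$ and every $m$-column $C$, a permutation $\sigma_C$ that only depends on the atom of $\p_{m+1}$ containing the bottom of $C$;
\item for every $v\in V_n$, a set $\Omega_v$ of permutations of $\{1,\ldots,L(v)\}$, and one further permutation $\sigma_v^*$ called the \textbf{marker}. All of them are $\tau_{n-1}$-cheap.
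\end{itemize}
A \textbf{candidate} is a pair $(v,\sigma)$ with $v\in V_n$ and $\sigma\in\Omega_v\cup\{\sigma_v^*\}$. Assigning $\sigma$ to a column of $v$ determines its new order. Reading $\rho_j$, or the atoms of $\p_m$ with $m\leq n$, in this order gives a word that only depends on $(v,\sigma)$. The \textbf{name} of the candidate is the tuple of its $\rho_j$-words, $j\in J_n$. We put
$$k_j(v)=\lceil f_{j,n}(v)\rceil\qquad(v\in V_n,\ j\in J_n)$$
and we require the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} For each $v$, the integers $k_j(v)$ are non-negative. The names of the $(v,\sigma)$ with $\sigma\in\Omega_v$ are distinct and form a tree with branching numbers $(2^{k_j(v)})_{j\in J_n}$.
\item\label{P2} Among all candidates of step $n$, the $\rho_1$-word determines whether the permutation is a marker, and the name determines the $\p_{n-1}$-word.
\item\label{P3} The towers of a given height $h$ are divided into at most $2^{2\eps_nh}$ \textbf{kinds}. The integers $k_j(v)$ and the set of names of the candidates of $v$ only depend on the kind of $v$.
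\end{enumerate}
For $n=0$ there is a single tower $v$, of height $1$. By convention, $\Omega_v$ and $\sigma_v^*$ are then trivial and the name is empty.

\subsection{The inductive step}

Let $n\geq0$ and $\eps=\eps_{n+1}$, so that $8\eps=2^{-n-3}$.

\paragraph{Letters and fillings.}
If $n+1\in J$, choose a positive integer $b\geq\|f_{n+1,n}\|_\infty$ and put $A_{n+1}=\{*,1,2,\ldots,2^b\}$. A \textbf{letter} is a triple $(v,\sigma,r)$, where $(v,\sigma)$ is a candidate of step $n$ and $r\in A_{n+1}^{h_v}$. If $n+1\notin J$, the component $r$ is omitted throughout.

A letter has a $\p_n$-word. It also has a name indexed by $J_{n+1}$, in which $r$ serves as the $\rho_{n+1}$-word. By concatenation, a sequence of letters has a $\p_n$-word and a name. Let $\Lambda$ be the finite set of letters, and let $G_L$ be the groups given by Lemma~\ref{sorting} for $\Lambda$, $\tau_n$ and $\eps$.

We choose $\p_{n+1}$ so that $f_{j,n}$ and $f_{j,n+1}$ are constant on its atoms for $j\in J_{n+1}$. Its heights are taken large enough for $G_{L(u)}$ to exist for every $u\in V_{n+1}$, and for the estimates below to hold. These requirements only involve data that are already fixed.

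Let $u\in V_{n+1}$ traverse the towers $v_1,\ldots,v_L$. A \textbf{filling} of $u$ is a sequence of letters $(v_i,\sigma_i,r_i)_{1\leq i\leq L}$ such that
\begin{itemize}
\item $\sigma_1=\sigma_{v_1}^*$ and $r_1=*\cdots*$;
\item for $i\geq2$, we have $\sigma_i\in\Omega_{v_i}$ and $r_i$ does not contain $*$.
\end{itemize}
By~\ref{P1}, the fillings of $u$ have distinct names. These names form a tree with branching numbers $2^{m_j}$, where
$$m_j=\sum_{i\geq2}k_j(v_i)\quad(j\in J_n),\qquad m_{n+1}=b(h_u-h_{v_1}).$$
In both cases $m_j\geq f_{j,n}(u)-\bar h_n\|f_{j,n}\|_\infty$. For large heights, Lemma~\ref{approx} gives $f_{j,n+1}(u)\geq0$ and $f_{j,n}(u)\geq f_{j,n+1}(u)+8\eps h_u$. Hence, for large heights,
\begin{equation}\label{slack}
k_j(u)\geq0\quad\text{and}\quad m_j\geq k_j(u)+4\eps h_u\qquad(j\in J_{n+1}).
\end{equation}

\paragraph{Choice of the permutations of the $n$-columns.}
The group $G_L$ has at most $2^{\eps h_u}$ orbits on $\Lambda^L$. By~\eqref{slack} and Lemma~\ref{pigeon}, some orbit $O_u$ contains a set of fillings of $u$ whose names form a tree with branching numbers at least
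\begin{equation}\label{big}
2^{k_j(u)+3\eps h_u}\qquad(j\in J_{n+1}).
\end{equation}
Pick one filling $\lambda^u=(v_i,\sigma_i,r_i)_i$ of $u$ in $O_u$. In every column of $u$, we assign the permutation $\sigma_i$ to the $i$-th $n$-column. We define $\rho_{n+1}$ on this $n$-column so that it reads $r_i$ in the new order.

If a column of $u$ is now given a permutation $\sigma\in G_L$, then its name and its $\p_n$-word are those of $\lambda^u\circ\sigma$. Every element of $O_u$ is obtained in this way.

\paragraph{Choice of the new candidates.}
The kind of $u$ is the tuple $\big(h_u,L(u),O_u,(k_j(u))_{j\in J_{n+1}}\big)$. For a given height $h$, there are at most $h2^{\eps h}$ possible pairs $(L(u),O_u)$, and the number of possible $(k_j(u))_j$ is polynomial in $h$. For large heights, there are thus at most $2^{2\eps h}$ kinds of height $h$, and also $\eps h\geq1$.

For each kind that occurs, fix one subset of its orbit whose names are distinct and form a tree as in~\eqref{big}. For each height $h$, go through the kinds in non-decreasing order of $k_1$. For each of them, reserve $2^{k_1}+1$ roots of its tree that have not been reserved before; recall that roots are $\rho_1$-words. This is possible because the number of words reserved up to and including this kind is at most
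$$2^{2\eps h}(2^{k_1}+1)\leq2^{k_1+3\eps h}.$$
Above $2^{k_1}$ of the reserved roots, keep a tree with branching numbers $(2^{k_j})_j$. Above the remaining root, keep a single element.

Let $u$ be a tower of this kind. For each kept $\lambda\in O_u$, choose $\sigma\in G_{L(u)}$ with $\lambda^u\circ\sigma=\lambda$. The permutations coming from the tree form $\Omega_u$, and the remaining one is $\sigma_u^*$. They are $\tau_n$-cheap, and~\ref{P1} and~\ref{P3} hold by construction.

The $\rho_1$-word of a candidate determines its height, its kind, and whether it is a marker. The full name then determines $\lambda$, and hence the $\p_n$-word. This proves~\ref{P2} and completes the induction.

\subsection{Computation of the entropy}

Let $T$ be the resulting mutant. Every $n$-column has received one of the candidates of its tower. By Proposition~\ref{mutant}, $T$ is a minimal homeomorphism satisfying the first two items of Theorem~\ref{thA}.

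\begin{lemma}\label{separate}
The family $(\rho_j(T^ix))_{i\in\Z,\,j\in J}$ determines $x$.
\end{lemma}

\begin{proof}
We first show by induction that $(\rho_1(T^ix))_i$ determines the times of visit to $B_n$. For $n=1$ this holds because $B_1=\{\rho_1=*\}$. If the visits to $B_n$ are known, we can cut the sequence into the $\rho_1$-words of the successive $n$-columns. By~\ref{P2}, we see which of them carry a marker. By the definition of a filling, these are exactly the ones that begin an $(n+1)$-column.

So the family determines the name of the $(n+1)$-column of $x$ and the new rank of $x$ in it. By~\ref{P2}, it determines the atom of $\p_n$ containing $x$, for every $n$.
\end{proof}

\begin{lemma}\label{compute}
For $j\in J$ and $\mu\in\M(S)$, the map $\xi=(\rho_1,\ldots,\rho_j)$ satisfies
$$\hmu(T,\xi)=g_1(\mu)+\cdots+g_j(\mu).$$
\end{lemma}

\begin{proof}
Let $n\geq j$. We use the notation of Lemma~\ref{names}, and we write $p=\mu(B_n)$ and $K(v)=k_1(v)+\cdots+k_j(v)$.

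\textit{Upper bound.} Draw a height $h$ with probability $p(1-p)^{h-1}$. Then draw uniformly a kind of height $h$, if there is one. Finally, draw uniformly one of the $\xi$-words of the candidates of this kind. By~\ref{P1} and~\ref{P3}, the $\xi$-word of any column of $v\in V_n$ is drawn with probability at least
$$p(1-p)^{h_v-1}\,2^{-2\eps_nh_v}\,2^{-K(v)-1}.$$
By~\eqref{gibbs} and~\eqref{kac},
$$\Phi_n\leq\eta(p)+2\eps_n+(j+1)p+\sum_{i\leq j}\int f_{i,n}\dmu.$$

\textit{Lower bound.} Let $u\in V_{n+1}$, and let $w^1,\ldots,w^L$ be the $\xi$-words of the $n$-columns in a column of $u$. They only depend on $u$. By~\ref{P1}, the permutations in $\Omega_u$ produce at least $2^{K(u)}$ distinct rearrangements of $(w^1,\ldots,w^L)$. All of these have the same mass under $q_n^{\otimes L}$, so $\prod_iq_n(w^i)\leq2^{-K(u)}$. Taking logarithms and summing over the towers gives
$$\Phi_n\geq\sum_{u\in V_{n+1}}\mu(B_u)K(u)\geq\sum_{i\leq j}\int f_{i,n+1}\dmu.$$

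Both bounds tend to $g_1(\mu)+\cdots+g_j(\mu)$, and Lemma~\ref{names} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
By Lemma~\ref{separate}, the maps $\rho_j\circ T^i$ generate the Borel $\sigma$-algebra. Lemma~\ref{compute} and the Kolmogorov--Sinai theorem give $\hmu(T)=g(\mu)$. If $J=\{1\}$, the coding by $\rho_1$ is continuous and injective, so $T$ is topologically conjugate to a subshift.

For the last assertion, take $g$ constant equal to $\alpha$, with $g_j=1$ for all $j$ if $\alpha=+\infty$. The variational principle gives $\htop(T)=\alpha$.
\end{proof}

\section{On odometers and Bernoulli shifts}\label{secB}

We now turn to Theorem~\ref{thB}. We use the Jewett--Krieger theorem~\cite{Kri}: every aperiodic ergodic system is conjugate to a uniquely ergodic Cantor minimal homeomorphism.

\subsection{Transitivity}

Two orbit equivalences can be composed at little cost if their large jumps occur at very different scales. This is where irregular thick functions are useful.

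\begin{proposition}\label{trans}
The relation $\approx$ is transitive.
\end{proposition}

\begin{proof}
Suppose that $Sx=T^{a(x)}x$ and $Tx=U^{b(x)}x$, where $a$ is $\tau'$-bounded and $b$ is $\tau''$-bounded. Then $Sx=U^{c(x)}x$, and up to sign $c(x)-a(x)$ is a sum of $|a(x)|$ terms $b(T^ix)-1$. Let $r,s\in\N^*$. If $|a(x)-1|<s$, and $|b(T^ix)-1|<r$ for $-s\leq i<s$, then $|c(x)-1|\leq s-1+s(r-1)<rs$. Hence
$$\mu(|c-1|\geq rs)\leq\tau'(s)+2s\tau''(r).$$
The cocycles in the opposite direction give the symmetric bound $\tau''(r)+2r\tau'(s)$. So, given a thick $\tau$, it suffices to find thick $\tau',\tau''$ such that for every $t\geq1$ there are $r,s$ with
\begin{equation}\label{compose}
rs\leq t\quad\text{and}\quad2r\tau'(s)+2s\tau''(r)\leq\tau(t).
\end{equation}

Put $M_1=1$. Given $M_k$, define
$$\delta_k=\frac{2^{-k-1}\tau(M_k^2)}{M_k^2\,\tau(1)},\qquad\pi_k(n)=\delta_k\,\tau(2M_kn)\,\mathbf 1_{n<M_{k+1}},$$
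where $M_{k+1}>M_k$ is so large that $\sum_n\pi_k(n)/n\geq1$. The functions $\tau'=\sum_{k\text{ odd}}\pi_k$ and $\tau''=\sum_{k\text{ even}}\pi_k$ are finite, non-increasing and thick.

Let $M_k^2\leq t<M_{k+1}^2$. If $k$ is odd, take $r=M_k$ and $s=\lfloor t/M_k\rfloor$. If $k$ is even, exchange these two values. Both are at least $M_k$, so the $\pi_j$ with $j<k$ vanish at $r$ and $s$. Since $2M_k\lfloor t/M_k\rfloor\geq t$, we get
$$2r\tau'(s)+2s\tau''(r)\leq2M_k\delta_k\tau(t)+\sum_{j>k}2t\delta_j\tau(1)\leq\sum_{j\geq k}2^{-j}\tau(t).$$
This proves~\eqref{compose}.
\end{proof}

\subsection{Absorption of Bernoulli shifts}

We need the blowing-up property of product measures. Let $\pi$ be a product probability measure on $\Lambda^L$, let $\pi(O)\geq2^{-\eps L}$, and let $F$ be the Hamming distance to $O$. McDiarmid's inequality~\cite{McD} gives $\pi(F\leq\mathbb EF-s)\leq e^{-2s^2/L}$. Taking $s=\mathbb EF$, we obtain
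\begin{equation}\label{blow}
\mathbb EF\leq\sqrt\eps\,L.
\end{equation}

\begin{proposition}\label{absorb}
If $S$ is aperiodic and ergodic and $R$ is a Bernoulli shift, then $S\approx S\times R$.
\end{proposition}

\begin{proof}
Let $\tau$ be thick. We may assume that $S$ is a uniquely ergodic Cantor minimal homeomorphism. Let $R$ be the shift on $(Y,\nu)^{\Z}$, and let $(\mathcal Q_n)_{n\geq0}$ be refining finite partitions of $Y$ that separate points. We build a mutant of $S\times R$ which is conjugate to $S$.

The \textbf{label} of an $n$-column of $S\times R$ consists of its tower and of the $\mathcal Q_n$-word of the $Y$-coordinates along it, read in the original order. Given $\p_n$, apply Lemma~\ref{sorting} to the set $\Lambda$ of these labels, to $\tau_n$, and to $\eps=(2^n\bar h_n)^{-2}$. Choose $\p_{n+1}$ so that $G_{L(u)}$ exists for every $u\in V_{n+1}$.

Let $u$ traverse $v_1,\ldots,v_L$. Conditionally on the $X$-coordinate, the sequence $\lambda\in\Lambda^L$ of labels in a column of $u$ has a product law that only depends on $u$. Some $G_L$-orbit has probability at least $2^{-\eps L}$. Let $O_u$ be the set of its elements whose towers are $v_1,\ldots,v_L$ in this order, and fix $\lambda^u\in O_u$.

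For each $\lambda$, choose a nearest $\lambda'\in O_u$ and some $\sigma\in G_L$ with $\lambda'\circ\sigma=\lambda^u$. Assign $\sigma$ to the columns of $u$ whose sequence of labels is $\lambda$. Then
\begin{equation}\label{types}
v_{\sigma(i)}=v_i\quad\text{for all }i.
\end{equation}
By~\eqref{blow}, $\lambda\circ\sigma$ differs from $\lambda^u$ in at most $\sqrt\eps L$ places on average.

Call a point \textbf{$n$-good} if the label of its $n$-column is $\lambda^u_i$, where $u$ is the tower of its $(n+1)$-column and $i$ is the new position of its $n$-column. The points that are not $n$-good have measure at most $\bar h_n\sqrt\eps=2^{-n}$. So almost every point is $n$-good for all large $n$.

Let $T$ be the mutant. Its cocycles are $\tau$-bounded by Proposition~\ref{mutant}. For $z=(x,y)$, put $\Psi_n(z)=S^iB_v$, where $v$ is the tower of the $n$-column of $z$ and $i$ is the new rank of $z$ in it, counted from $0$. By~\eqref{types}, $\Psi_{n+1}(z)\subset\Psi_n(z)$, so these atoms decrease to a point $\Psi(z)\in X$. This is the analogue of the factor map from an odomutant to its odometer in~\cite{Cor}. We have $\Psi T=S\Psi$ almost everywhere, and $\Psi$ preserves the measure by unique ergodicity.

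It remains to recover $z$ from $\Psi(z)$ when $z$ is eventually good and $x$ is not in the orbit of $x^-$. For large $n$, the atom $\Psi_{n+1}(z)$ gives the label of the $n$-column of $z$. This label determines the labels of all its subcolumns, and hence its new order. Together with $\Psi_n(z)$, it thus gives the original rank of $z$. So we know the atom of $\p_n$ containing $x$, and the $\mathcal Q_n$-word of $y$ on an interval that increases to $\Z$. This determines $z$, so $\Psi$ is an isomorphism.
\end{proof}

\subsection{Removing the odometer factor}

A mutant of an odometer keeps its eigenvalues, since columns are moved as a whole. To reach a Bernoulli shift, we split a few columns so as to randomize the phase, in the spirit of Ornstein's random spacers.

We use three theorems of Ornstein~\cite{Orn}. A finitely valued factor of an i.i.d.\ process is Bernoulli (or trivial). The class of such processes is closed for the $\bar d$-distance. A system on an atomless space in which every finite partition generates such a process is a Bernoulli shift. Recall that two stationary processes are at $\bar d$-distance at most $\delta$ if they can be coupled so that, at each time, they differ with probability at most $\delta$.

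\begin{proposition}\label{bern}
Let $O$ be an odometer, let $R$ be the Bernoulli shift with base $([0,1],\mathrm{Leb})^{\N}$, and let $\tau$ be thick. Then $S=O\times R$ is orbit equivalent to a Bernoulli shift, with $\tau$-bounded cocycles. One can take this Bernoulli shift to be $R$.
\end{proposition}

\begin{proof}
The odometer has a Kakutani--Rokhlin sequence with one tower, of height $h_n$, at each step. We may pass to a subsequence as we go. Given $h_n$, choose an integer $w_n\geq4^{n+1}$ such that $p_n=w_n^{-1/2}$ satisfies
\begin{equation}\label{wn}
2p_n\leq2^{-n-1}\tau(4w_nh_n)\quad\text{and}\quad p_n\log(4w_nh_n)\leq 2^{-n}.
\end{equation}
This is possible because a thick function is not $O(t^{-1/2})$. Then choose $h_{n+1}\geq2^nw_nh_n$.

\textit{Construction.} Every point carries independent uniform variables $U_0,U_1,\ldots$, given by the coordinate at time $0$ of $R$. Using the value of $U_n$ at the bottom of each $n$-column, we \textbf{flag} this column with probability $p_n$. Independently, we attach to it a uniform integer $r\in\{0,\ldots,h_n-1\}$.

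Consider two successive flagged $n$-columns in the same $(n+1)$-column. The $n$-columns from the first one (included) to the second one (excluded) form a \textbf{run}. A run is \textbf{short} if it has at most $w_n$ columns. Let $\gamma_n$ send the point of rank $k$ in a short run to the point of rank $k-r$, modulo the size of the run, where $r$ is attached to its first column. Outside the short runs, $\gamma_n$ is the identity. Put
$$\Gamma_n=\gamma_{n-1}\cdots\gamma_0,\qquad T_n=\Gamma_n^{-1}S\Gamma_n,\qquad T_0=S.$$
The bijection $\Gamma_n$ preserves every $n$-column, and hence the measure.

\textit{The cocycles.} Let $E_n$ be the union of the flagged $n$-columns and of their predecessors, so that $\mu(E_n)\leq2p_n$. Let $z\notin E_n$. Then $\gamma_n$ acts as a single power of $S$ on the union of the $n$-column of $z$ and the next one. So the two cocycles between $S$ and $T_{n+1}$ take the same values at $z$ as those between $S$ and $T_n$. Besides, $\Gamma_{n+1}$ moves points by less than $2w_nh_n$. So the cocycles between $S$ and $T_{n+1}$ satisfy $|c-1|<4w_nh_n$ everywhere.

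Since $\sum\mu(T_{n+1}\neq T_n)<+\infty$, the sequences $T_nz$ and $T_n^{-1}z$ are eventually constant for almost every $z$, and so are both cocycles. The limit $T$ is a p.m.p.\ bijection with the same orbits as $S$. If one of its cocycles satisfies $|c(z)-1|\geq t\geq 1$, then the last $n$ with $z\in E_n$ satisfies $4w_nh_n>t$. By~\eqref{wn}, both cocycles are $\tau$-bounded and $\log$-integrable. By Kerr and Li's theorem, $T$ has infinite entropy. By Ornstein's isomorphism theorem~\cite{Orn}, it remains to prove that $T$ is Bernoulli.

\textit{The Bernoulli property.} Let $\xi$ be a finitely valued map such that $\xi(z)$ only depends on the rank of $z$ in its $m$-column and on the values of $U_0,\ldots,U_{m-1}$ along this column. Such maps approximate every finite partition. So it suffices to show that $(T,\xi)$ is a $\bar d$-limit of factors of i.i.d.\ processes.

Let $n\geq m$. Given the odometer coordinate, the words read by $\xi\circ\Gamma_n^{-1}$ on the successive $n$-columns are i.i.d., and they are independent of the variables $U_j$ with $j\geq n$. Let $\Xi$ be the stationary process obtained by concatenating such words with a uniform phase.

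Define a process $\Xi'$ as follows. Mark the sites of $\Z$ independently, in such a way that $h_n$ consecutive sites contain a mark with probability $p_n$. Then fill the intervals between successive marks with independent samples of $\Xi$. The process $\Xi'$ is a factor of an i.i.d.\ process.

The process $(T,\xi)$ has the same law as $(\tilde T,\tilde\xi)$, where $\tilde T=\Gamma_{n+1}T\Gamma_{n+1}^{-1}$ and $\tilde\xi=\xi\circ\Gamma_n^{-1}\circ\gamma_n^{-1}$. The way $\tilde T$ moves along an $S$-orbit only depends on the odometer coordinate and on the variables $U_j$ with $j>n$. We condition on these data.

Call an $(n+1)$-column \textbf{intact} if it lies in no flagged $j$-column with $j>n$. The map $\tilde T$ runs through every intact column in the order of $S$. So the intact columns occupy disjoint time intervals, now deterministic, each divided into blocks of length $h_n$ corresponding to its $n$-columns. We couple the flags with the marks so that such an $n$-column is flagged exactly when its block contains a mark.

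Call an $n$-column \textbf{inner} if it belongs to a short run in an intact column and is neither the first nor the last column of this run. Condition on the flags and the marks. On the inner columns of a run, $\tilde\xi$ reads a sample of $\Xi$, because $r$ is uniform. Different runs give independent samples. The same holds for $\Xi'$ on the corresponding blocks, which contain no mark and are separated from those of other runs by marks. We can therefore complete the coupling so that the two processes agree on all inner columns. Hence
$$\bar d\big((T,\xi),\Xi'\big)\leq\sum_{j>n}p_j+2p_n+2(1-p_n)^{\lfloor w_n/2\rfloor}+\frac{2w_nh_n}{h_{n+1}}.$$
The first term accounts for the columns that are not intact, the second for the ends of the runs, and the last two for the $n$-columns lying in no short run. This bound tends to $0$ as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thB}]
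The relation is clearly reflexive and symmetric, and it is transitive by Proposition~\ref{trans}. The first item follows from Theorem~\ref{thA} and the Jewett--Krieger theorem. The second is Proposition~\ref{absorb}.

For the third, let $R$ be as in Proposition~\ref{bern}. Every odometer satisfies $O\approx O\times R\approx R$. By the second item, every Bernoulli shift $R'$ satisfies $R'\approx R'\times R\approx R$.
\end{proof}

\section{On preservation of entropy}\label{secC}

We first treat the case where one cocycle is $\log$-integrable, and then reduce Theorem~\ref{thC} to it.

\begin{proposition}\label{oneside}
Let $S$ and $T$ be aperiodic p.m.p.\ bijections with the same orbits. If $c_T$ is $\log$-integrable, then $\hmu(S)=\hmu(T)$.
\end{proposition}

The inequality $\hmu(T)\leq\hmu(S)$ is already contained in the proof of~\cite[Theorem~A]{KL}, under the weaker assumption that $c_T$ has finite Shannon entropy. We include a short proof of the case we need.

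\begin{proof}
By~\eqref{gibbs} with $q(k)$ proportional to $k^{-2}$, the map $c_T$ has finite entropy. So it suffices to prove that $\hmu(S,\xi)=\hmu(T,\xi)$ for every countably valued $\xi$ of finite entropy that determines $c_T$. Put
$$W_n(x)=(\xi(T^ix))_{0\leq i<n},\qquad F_n(x)=\big\{j\in\Z\mid S^jx\in\{x,\ldots,T^{n-1}x\}\big\}.$$
By following the values of $c_T$, we see that $W_n(x)$ and the pair $\big(F_n(x),(\xi(S^jx))_{j\in F_n(x)}\big)$ determine each other.

\textit{First inequality.} Take a Rokhlin tower $E,TE,\ldots,T^{n-1}E$ whose complement $Z$ has measure at most $1/n$. By concavity, $\sum_{i<n}\mu(E)\Hmu(W_n\mid T^iE)\leq\Hmu(W_n)$, where we condition on the set $T^iE$. Replacing $E$ by some $T^iE$, we may assume that $\mu(E)\Hmu(W_n\mid E)\leq\Hmu(W_n)/n$.

Let $\chi$ record whether a point is in $E$, in $Z$ or elsewhere, together with $W_n$ on $E$ and $\xi$ on $Z$. If $x\notin Z$, there is a unique $j$ with $S^{-j}x\in E$ and $j\in F_n(S^{-j}x)$, and $\chi(S^{-j}x)$ gives $\xi(x)$. So the $S$-translates of $\chi$ determine $\xi$, and
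$$\hmu(S,\xi)\leq\Hmu(\chi)\leq\eta(\mu(E))+\eta(\mu(Z))+\frac{\Hmu(W_n)}n+\int_ZI_0\dmu.$$
Letting $n\to\infty$ gives $\hmu(S,\xi)\leq\hmu(T,\xi)$.

\textit{Second inequality.} Fix $m\geq1$. Let $M(x)$ be the least integer such that $S^{-1}x,\ldots,S^{-m}x$ belong to $\{T^ix:|i|\leq M(x)\}$. Call $j\in F_n(x)$ a \textbf{boundary site} if $\{j-m,\ldots,j-1\}\not\subset F_n(x)$. The site corresponding to $T^ix$ can only be a boundary site if $M(T^ix)>\min(i,n-1-i)$. By dominated convergence, every non-negative integrable $f$ satisfies
\begin{equation}\label{boundary}
\int\sum_{j\text{ boundary site}}f(S^jx)\dmu(x)\leq\int f\min(2M,n)\dmu=o(n).
\end{equation}
Given $F_n$, draw symbols on its sites from left to right. Use the law of $\xi$ at boundary sites, and its conditional law given the $m$ previous symbols elsewhere. By~\eqref{gibbs}, \eqref{boundary} and the $T$-invariance of $\mu$,
$$\Hmu(W_n)\leq\Hmu(F_n)+n\int I_m^S\dmu+o(n).$$
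It remains to prove that $\Hmu(F_n)=o(n)$.

Let $d_1,\ldots,d_{n-1}$ be the gaps between consecutive elements of $F_n$, and let $N_t$ be the number of gaps larger than $t$. These gaps split $F_n$ into $N_t+1$ clusters, and the $T$-path visits all of them. So this path makes at least $N_t$ jumps larger than $t$, and $\int N_t\dmu\leq n\,\mu(|c_T|>t)$. On the other hand, $\int N_t\dmu\leq\int N_1\dmu=o(n)$ by~\eqref{boundary}. Since $\sum_{t\geq1}\mu(|c_T|>t)\log(1+1/t)=\int\log|c_T|\dmu$ is finite, dominated convergence gives
$$\int\sum_i\log d_i\dmu=\sum_{t\geq1}\log(1+1/t)\int N_t\dmu=o(n).$$
The set $F_n$ is determined by its gaps and by the rank of $0$. For $s>1$, apply~\eqref{gibbs} to each gap with $q(d)=d^{-s}/\zeta(s)$, where $\zeta(s)=\sum_{d\geq1}d^{-s}$. We get $\Hmu(F_n)\leq n\log\zeta(s)+o(n)$. Since $\zeta(s)\to1$ as $s\to\infty$, we are done.
\end{proof}

\begin{proposition}\label{third}
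Under the hypothesis of Theorem~\ref{thC}, there is a p.m.p.\ bijection $U$ with the same orbits such that $Sx=U^{a(x)}x$ and $Tx=U^{b(x)}x$, with $a$ and $b$ $\log$-integrable.
\end{proposition}

\begin{proof}
Put $m(t)=\min(\mu(|c_S|>t),\mu(|c_T|>t))$ and $t_k=2^{2^k}$. Since $m$ is non-increasing, the hypothesis gives $\sum_k2^km(t_k)<+\infty$.

For each $k\geq0$, take a Rokhlin tower of height $t_k^2$ whose complement has measure at most $1/t_k$. We take it for $S$ if $m(t_k)=\mu(|c_T|>t_k)$, and for $T$ otherwise. Let $\mathcal E_k$ be the equivalence relation whose classes are the orbit segments crossing this tower and the singletons outside it. Let $Z_k$ be the set of points $x$ that are not $\mathcal E_k$-equivalent to both $Sx$ and $Tx$. Such a point lies outside the tower, or in its first or last $t_k$ levels, or has a jump larger than $t_k$ for the relevant cocycle. Hence
$$\mu(Z_k)\leq m(t_k)+3/t_k.$$

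Let $\kappa(x)$ be the least $k$ such that $x\notin\bigcup_{j\geq k}Z_j$. It is finite almost everywhere, and
$$\int2^\kappa\dmu\leq1+\sum_k2^{k+1}\mu(Z_k)<+\infty.$$
The relations $\mathcal R_k=\bigcap_{j\geq k}\mathcal E_j$ are increasing, and their classes have at most $t_k^2$ points. The points $x$, $Sx$ and $Tx$ are $\mathcal R_{\kappa(x)}$-equivalent. So the union of the $\mathcal R_k$ is the orbit relation, on an invariant set of full measure.

Fix a Borel linear order on $X$ and use it to order the $\mathcal R_0$-classes. Order each $\mathcal R_{k+1}$-class by concatenating its $\mathcal R_k$-classes, sorted by their least elements. This gives a linear order on almost every orbit, with finitely many points between any two. The points that are first or last in their orbit form a Borel set meeting each infinite orbit at most twice, so this set is null.

The successor map $U$ is therefore a p.m.p.\ bijection with the same orbits as $S$ and $T$. Finally, $\log|a|$ and $\log|b|$ are at most $\log(t_\kappa^2)=2^{\kappa+1}$, which is integrable.
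\end{proof}

\begin{proof}[Proof of Theorem~\ref{thC}]
Propositions~\ref{third} and~\ref{oneside} give $\hmu(S)=\hmu(U)=\hmu(T)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
The first item follows from Theorems~\ref{thB} and~\ref{thC}.

For the second, suppose that $\log=O(\varphi+\psi)$. With $m$ as above, let $Y$ be a random positive integer such that $\mathbb P(Y>t)=m(t)$. It is stochastically dominated by both $|c_S|$ and $|c_T|$. So $\varphi(Y)+\psi(Y)$ is integrable, and hence so is $\log Y$. This is the hypothesis of Theorem~\ref{thC}.

If $\log\neq O(\varphi+\psi)$, apply Lemma~\ref{gauge} with all the maps equal to $\varphi+\psi$. Theorem~\ref{thB} then connects an odometer to a Bernoulli shift with $(\varphi+\psi)$-integrable cocycles.
\end{proof}

\appendix
\section{Proofs of the combinatorial lemmas}\label{app}

\begin{proof}[Proof of Lemma~\ref{sorting}]
Let $a=\max(|\Lambda|,2)$. A \textbf{window of type $\ell$} is an interval of $w_\ell=\ell a^\ell+2$ integers. It consists of its two endpoints and of $a^\ell$ consecutive blocks of length $\ell$. We let the symmetric group permute the blocks, by translations, and fix the endpoints. This action has two properties.
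\begin{enumerate}[label=(\roman*)]
\item For each of its permutations $\sigma$, we have $\sigma(i+1)\neq\sigma(i)+1$ for at most $a^\ell+1\leq2w_\ell/\ell$ indices $i$, and $|\sigma(i+1)-\sigma(i)-1|\leq w_\ell$ for all $i$.
\item It has at most $2^{4w_\ell/\ell}$ orbits on $\Lambda^{w_\ell}$. Indeed, an orbit is given by two letters and by a multiset of $a^\ell$ words chosen among at most $a^\ell$. This leaves at most $a^2\binom{2a^\ell-1}{a^\ell}\leq16^{a^\ell}$ possibilities.
\end{enumerate}

Since $w_{\ell+1}\leq2aw_\ell$, we have $\sum_{w_\ell\leq n<w_{\ell+1}}\tau(n)/n\leq2a\,\tau(w_\ell)$. Thickness thus gives $\sum_\ell\tau(w_\ell)=+\infty$. Fix integers $\ell_1\geq\ell_0\geq8/\eps$ with $\sum_{\ell=\ell_0}^{\ell_1}\tau(w_\ell)\geq2$, and put
$$p_\ell=\tau(w_\ell)-\tau(w_{\ell+1})\quad(\ell_0\leq\ell<\ell_1),\qquad p_{\ell_1}=\tau(w_{\ell_1}).$$
From now on all indices range in $[\ell_0,\ell_1]$. We have $\sum_{j\geq\ell}p_j=\tau(w_\ell)$, and therefore
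$$Z:=\sum_\ell\ell p_\ell\geq\sum_\ell\tau(w_\ell)\geq2.$$
The numbers $\theta_\ell=\ell p_\ell/Z$ sum to $1$. In $\{1,\ldots,L\}$, place $\lfloor\theta_\ell L/w_\ell\rfloor$ windows of type $\ell$ for each $\ell$, all disjoint. At most $r=\sum_\ell w_\ell$ points are left uncovered. Let $G_L$ be the product of the groups of these windows, acting trivially on the uncovered points. It fixes $1$ and $L$.

Let $\sigma\in G_L$ and $t\geq1$. By (i), the number of indices with $|\sigma(i+1)-\sigma(i)-1|\geq t$ is at most
$$\sum_{\ell:\,w_\ell\geq t}\frac{\theta_\ell L}{w_\ell}\cdot\frac{2w_\ell}\ell\leq L\sum_{\ell:\,w_\ell\geq t}p_\ell\leq\tau(t)L.$$
Since $G_L$ is a group, its elements are $\tau$-cheap. By (ii), it has at most $a^r2^{4L/\ell_0}\leq a^r2^{\eps L/2}$ orbits on $\Lambda^L$. This is at most $2^{\eps L}$ when $L$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{pigeon}]
We argue by induction on $d$, the case $d=1$ being the usual pigeonhole principle. By the induction hypothesis, above each root there is a tree with branching numbers $\lceil N_2/D\rceil,\ldots,\lceil N_d/D\rceil$ that lies in a single class. This class is the same for at least $\lceil N_1/D\rceil$ roots, and we keep that many of them.
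\end{proof}

\end{document}
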